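\documentclass[a4paper]{article}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{cnj}[dfn]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{plan}{Outline of the paper}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Eis}{\mathrm{Eis}}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\ind}{ind}
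\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Elliptic units and the Heegner point main conjecture\\ at inert Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve with a rational $p$-isogeny, where $p$ is an odd prime of good reduction. Perrin-Riou's Heegner point main conjecture for $E$ has been known when $p$ splits in the imaginary quadratic field. We prove it when $p$ is inert, including the power of $p$ and with no condition on the isogeny character. The proof rests on a congruence between the $\Lambda$-adic Heegner class and elliptic units, and uses no $p$-adic $L$-function.
\end{abstract}
\tableofcontents

\section{Introduction}
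We fix an elliptic curve $E/\Q$ of conductor $N$, with newform $f=\sum a_nq^n$, and an odd prime $p\nmid N$ which is \textit{Eisenstein}, i.e.\ $E[p]$ is a reducible $G_\Q$-module. Then $E$ is ordinary at $p$ and
\[
E[p]^{\mathrm{ss}}\cong\F_p(\phi)\oplus\F_p(\psi),
\]
where $\phi$ is unramified at $p$ and $\phi\psi$ is the mod $p$ cyclotomic character. We also fix an imaginary quadratic field $K$ of discriminant $-D$ and assume the following conditions throughout.
\begin{list}{}{}
\item[(Heeg)] Every prime dividing $N$ splits in $K$.
\item[(disc)] $D$ is odd, $D\neq3$ and $p\nmid D$.
\end{list}

Let $K_\infty=\bigcup_mK_m$ be the anticyclotomic $\Z_p$-extension of $K$. Put $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=\Z_p[[\Gamma]]$. We consider the $\Lambda$-modules
\[
\fS(E)=\varprojlim_m\varprojlim_k\mathrm{Sel}_{p^k}(E/K_m),\qquad
\fX(E)=\Hom\bigl(\mathrm{Sel}_{p^\infty}(E/K_\infty),\Q_p/\Z_p\bigr).
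\]
Let $\pi:X_0(N)\to E$ be a modular parametrization with $\pi(\infty)=0$. Its Manin constant $c_\pi$ is defined by $\pi^*\omega_E=c_\pi f\,dq/q$, where $\omega_E$ is a N\'eron differential. An ideal $\mathfrak N$ with $\cO_K/\mathfrak N\cong\Z/N\Z$ gives Heegner points $P_n\in E(K[p^n])$ over the ring class fields of conductor $p^n$. Let $\alpha$ be the unit root of $X^2-a_pX+p$. The points
\begin{equation}\label{stab}
\alpha^{-n}\left(P_n-\alpha^{-1}P_{n-1}\right)\in E(K[p^n])\otimes\Z_p\qquad(n\geq1)
\end{equation}
are trace compatible, and their traces to the fields $K_m$ define a class $\kappa_\pi\in\fS(E)$.

\begin{cnj}[Perrin-Riou \cite{PR87}]\label{conj}
The modules $\fS(E)$ and $\fX(E)$ have $\Lambda$-rank one, and
\[
\ch_\Lambda\bigl(\fX(E)_\tors\bigr)=c_\pi^{-2}\,\ch_\Lambda\bigl(\fS(E)/\Lambda\kappa_\pi\bigr)^2 .
\]
\end{cnj}

The conjecture makes sense at every good ordinary prime. When the Galois image is large, Howard \cite{Ho} proved one divisibility, and the equality is now known in many cases (see \cite{BCK} for example). At Eisenstein primes we have the following result.

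\begin{thm}[Castella--Grossi--Lee--Skinner \cite{CGLS}, Castella--Grossi--Skinner {\cite[Theorem C]{CGS}}]
Assume that $p$ splits in $K$ and that $\phi(p)\neq1$. Then Perrin-Riou's conjecture holds.
\end{thm}

Keller and Yin \cite{KY} removed the condition $\phi(p)\neq1$. These works translate Conjecture \ref{conj} into a main conjecture for the $p$-adic $L$-function of Bertolini--Darmon--Prasanna, and they compare this function with Katz's $p$-adic $L$-function through a congruence of Kriz \cite{Kr}. Both functions, and the Selmer groups attached to them, require two primes of $K$ above $p$. The inert case has therefore remained open. Our main result settles it.

\begin{thmA}[\S\ref{secA}]
Let $p\nmid2N$ be an Eisenstein prime for $E$, and assume (Heeg) and (disc). Then Conjecture \ref{conj} holds for every $\pi$. In particular it holds when $p$ is inert in $K$.
\end{thmA}

The prime $p=3$, anomalous primes, curves with a rational point of order $p$ and fields of class number divisible by $p$ are all allowed. The proof does not distinguish between split and inert $p$. We do not treat primes which ramify in $K$.

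The Kolyvagin system argument of \cite{CGLS, CGS} applies to inert $p$ and gives one divisibility in $\Lambda[1/p]$ (Theorem \ref{koly}). Following the strategy of Greenberg--Vatsal \cite{GV}, we obtain the equality by computing Iwasawa invariants.

\begin{thmB}[Propositions \ref{lambda} and \ref{mu}]
Under the assumptions of Theorem A, the modules $\fS(E)$ and $\fX(E)$ have rank one, and we have the following equalities:
\begin{enumerate}
\item[(1)] $\lambda(\fX(E)_\tors)=2\lambda(\fS(E)/\Lambda\kappa_\pi)$.
\item[(2)] $\mu(\fX(E)_\tors)=0$ and $\mu(\fS(E)/\Lambda\kappa_\pi)=\ord_pc_\pi$.
\end{enumerate}
\end{thmB}

To prove Theorem B, we single out a stable lattice in $V_pE$ whose reduction is a non-split extension of $\F_p(\psi)$ by $\F_p(\phi)$. We show that the image of the Heegner class in the cohomology of $\F_p(\psi)$ is, up to Euler factors, a non-zero class of elliptic units (Theorem \ref{cong}). This is an identity between global classes, so no reciprocity law at $p$ is needed. The main conjecture for elliptic units then gives (1), and (2) follows by varying the lattice.

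Eisenstein descent of a single Heegner point by modular units goes back to Mazur \cite{Ma79} and Gross \cite{Gro}. Comparisons of Heegner classes with elliptic units in characteristic zero appear in \cite{LR, PoR}. Our non-vanishing argument adapts the method of Cornut \cite{Co}, and the idea of using this method to locate an optimal curve in its isogeny class is due to Vatsal \cite{Va}.

\begin{plan}
In \S2 we define an Euler characteristic for complexes whose cohomology is not torsion. In \S3 we collect what we need on Heegner points, Selmer complexes and elliptic units. The congruence is proved in \S4. In \S5 we deduce Theorems A and B and give an example.
\end{plan}

\begin{notation}
We fix embeddings of $\overline\Q$ into $\CC$ and $\overline{\Q}_p$. Put $\Omega=\Lambda/p\Lambda$, which is a discrete valuation ring, and $\KK=\Frac\Omega$. We write $\Lambda_{(p)}$ for the localization of $\Lambda$ at $(p)$, and $\iota$ for the involution which inverts the elements of $\Gamma$. For a statement $P$, the symbol $[P]$ is $1$ if $P$ holds and $0$ otherwise.

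We regard $\phi$ as a primitive Dirichlet character of conductor $F_0$. For $d$ prime to $F_0$ we put $\psi(d)=d\phi(d)^{-1}\in\F_p$. Note that $a_p\equiv\alpha\equiv\phi(p)\pmod p$, and that $\psi$ is ramified at the primes of $K$ above $p$. We put
\[
\cL=\{\ell\mid N:\ \ell\nmid F_0\},\qquad F=F_0\prod_{\ell\in\cL}\ell,
\]
so that $F$ and $N$ have the same prime divisors. By the Chebotarev density theorem we can fix a prime $r\nmid 6pND$ which splits in $K$ and satisfies $\psi(r)\neq1$.
\end{notation}

\section{Euler characteristics of complexes over the Iwasawa algebra}
Let $R$ be $\Lambda$ or $\Omega$. Let $v:\Frac(R)^\times\to\Z$ be the $\lambda$-invariant in the first case and the normalized valuation in the second. For a finitely generated torsion $R$-module $H$, we put $v(H)=v(\ch_RH)$.

We consider perfect complexes $C$ over $R$ such that $H^1(C)$ and $H^2(C)$ have rank at most one and the other cohomology modules are torsion. Let $x$ be a basis of $H^1(C)\otimes\Frac R$, and let $y$ be a basis of $\Hom_R(H^2(C),\Frac R)$. We omit $x$ or $y$ when the corresponding space is zero. If $x$ is $a$ times a generator of the double dual of $H^1(C)$, we put $\ind x=v(a)$. We define $\ind y$ in the same way, using a generator of $\Hom_R(H^2(C),R)$.

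\begin{dfn}
We put $\chi(C;x,y)=\sum_i(-1)^iv\bigl(H^i(C)_\tors\bigr)-\ind x-\ind y$.
\end{dfn}

\begin{lem}\label{euler}
We have the following statements.
\begin{enumerate}
\item[(1)] $\chi$ is additive in an exact triangle, provided that the connecting maps vanish over $\Frac R$ and the chosen bases correspond to each other.
\item[(2)] For $C^\vee=R\Hom_R(C,R)[-3]$, we have $\chi(C^\vee;y,x)=\chi(C;x,y)$.
\item[(3)] Let $R=\Lambda$. Suppose that the cohomology of $C\otimes\Lambda_{(p)}$ is free and that $x,y$ are bases over $\Lambda_{(p)}$. Then $\chi(C;x,y)=\chi(C\otimes^{L}\Omega;\bar x,\bar y)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the determinant functor of \cite{KM}. The element $x^{-1}\otimes y^{-1}$ is a basis of $\det_RC\otimes\Frac R$. Write it as $a$ times a generator of $\det_RC$. Localizing at the height-one primes, we see that $\chi(C;x,y)=v(a)$. Now (1) follows from the multiplicativity of $\det$, and (2) from $\det C^\vee\cong\det C$. In (3) we have $a\in\Lambda_{(p)}^\times$, and the element attached to $C\otimes^L\Omega$ is its reduction $\bar a$. The assertion follows since $\lambda(a)=v(\bar a)$.
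\end{proof}

\section{Heegner points, Selmer complexes and elliptic units}
\subsection{Heegner points}
Let $\cG=\Gal(K[p^\infty]/K)$. Its torsion subgroup $\Delta$ is finite, and $\cG/\Delta=\Gamma$. For each prime $\ell\mid NrD$ we choose a prime $\fn_\ell$ of $K$ above $\ell$, dividing $\mathfrak N$ if $\ell\mid N$. We call an integer $d$ \textit{admissible} if it is the product of a divisor of $D$ and of powers of primes dividing $Nr$. By multiplicativity we get an ideal $\fn_d$ with $\cO_K/\fn_d\cong\Z/d\Z$. Let $\sigma_d\in\cG$ be its Artin symbol.

Let $\cG^{\mathrm{rat}}\subset\cG$ be the group of Artin symbols of fractional ideals prime to $p$. Such an ideal has trivial symbol if and only if it is generated by a rational number. Hence
\begin{equation}\label{genus}
\Delta\cap\cG^{\mathrm{rat}}=\{\sigma_d:\ d\mid D\},
\end{equation}
and these elements are distinct. For the same reason, when $\ell\mid N$ the closed subgroup of $\Gamma$ generated by $\sigma_\ell$ has finite index $s_\ell$. For $a\in\Z_p^\times$ and $b\in\Z_p$ we have
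\begin{equation}\label{factor}
\mu(a-b\sigma_\ell^{\pm1})=0,\qquad\lambda(a-b\sigma_\ell^{\pm1})=s_\ell\,[a\equiv b\bmod p].
\end{equation}

Put $\cO_n=\Z+p^n\cO_K$ and $A_{n,d}=\CC/\fn_F\fn_d^{-1}$, where the ideals are regarded as invertible $\cO_n$-ideals. For admissible $M$, the cyclic isogeny $A_{n,1}\to A_{n,M}$ defines a point $x_n\in X_0(M)(K[p^n])$. The factor $\fn_F$ is inserted so that $A_{n,F}=\CC/\cO_n$; it only multiplies $\kappa_\pi$ by an element of $\Gamma$. When $dM\mid M'$, let $B_d:X_0(M')\to X_0(M)$ be the map $\tau\mapsto d\tau$. We have
\begin{equation}\label{Bd}
B_d(x_n)=\sigma_dx_n,\qquad B_d^*\left(q^k\,dq/q\right)=d\,q^{dk}\,dq/q .
\end{equation}
We suppress $B_1$ from the notation.

For $n\geq1$, the trace of $x_{n+1}$ to $K[p^n]$ is the divisor $T_px_n-x_{n-1}$. Thus any homomorphism $\pi:J_0(M)\to E$ with $\pi T_p=a_p\pi$ gives a class $\kappa_\pi\in\fS(E)$, by \eqref{stab} with $P_n=\pi(x_n-\infty)$. For a parametrization $\pi$ of level $N$ we put
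\[
\kappa_E=c_\pi^{-1}\kappa_\pi\in\fS(E)\otimes\Q_p .
\]
This is independent of $\pi$, since a homomorphism to $E$ is determined by the pull-back of $\omega_E$.

\begin{thm}[{\cite[\S4.1]{CGLS}, \cite[Theorem 6.5.1]{CGS}}]\label{koly}
Assume $E(K)[p]=0$. Then $\ch_\Lambda(\fX(E)_\tors)$ divides $\ch_\Lambda(\fS(E)/\Lambda\kappa_\pi)^2$ in $\Lambda[1/p]$.
\end{thm}

The $\Lambda$-adic Kolyvagin system is constructed in \cite[\S4.1]{CGLS} for both split and inert $p$, and its bottom class generates $\Lambda\kappa_\pi$. The divisibility is proved there away from the augmentation ideal, and in \cite{CGS} at that ideal. These Kolyvagin system arguments require $D$ to be prime to $Np$, but not that $p$ splits. We use Theorem \ref{koly} only in \S\ref{secA}.

\begin{thm}[Cornut {\cite[Theorem 3.1]{Co}}]\label{cornut}
Let $M$ be admissible. Let $\mathcal R\subset\cG$ be a finite set whose elements are distinct modulo $\cG^{\mathrm{rat}}$. Let $Q$ be a finite set of primes $\ell\nmid pM$ which are inert in $K$, and choose a place of $K[p^\infty]$ above each of them. Then for all large $n$ the reduction map to the supersingular points
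\[
\cG\to\prod_{\ell\in Q}X_0(M)^{\mathrm{ss}}(\F_{\ell^2})^{\mathcal R},\qquad g\mapsto\bigl(\mathrm{red}_\ell(\sigma gx_n)\bigr)_{\ell,\sigma}
\]
is surjective.
\end{thm}

We also need two facts on modular curves.

\begin{thm}[Ihara \cite{Ih}, Ribet {\cite[Theorem 4.3]{Ri84}}]\label{ihara}
We have the following statements.
\begin{enumerate}
\item[(1)] Let $M\geq3$ and let $\ell\equiv-1\pmod M$ be a prime. The complete, geometrically connected curve $X(M)$ over $\F_{\ell^2}$ has no non-trivial connected finite \'etale cover in which all supersingular points split completely.
\item[(2)] For a prime $\ell\nmid M$, every element of the kernel of $(B_1^*,B_\ell^*):J_0(M)^2\to J_0(M\ell)$ has the form $(x,-x)$.
\end{enumerate}
\end{thm}

\subsection{Selmer complexes}
Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $pN$. For a $\Z_p[G_S]$-module $W$, put $\mathbf W=W\otimes_{\Z_p}\Lambda$, where $G_S$ acts on $\Lambda$ by the inverse of the tautological character. Let $T=T_pE$, and let $T^-$ be its unramified quotient of rank one at $p$. We put $E[p]^-=T^-/p$, $\F_p(\phi)^-=\F_p(\phi)$ and $\F_p(\psi)^-=0$. For these four modules $W$, we define complexes by the exact triangles
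\begin{gather*}
C(W)\to R\Gamma(G_S,\mathbf W)\to\bigoplus_{\mathfrak p\mid p}R\Gamma(K_{\mathfrak p},\mathbf W^-),\\
C_0(W)\to C(W)\to\bigoplus_{w\mid N}L_w(W),\qquad\text{where }L_w(W)=R\Gamma(K_w,\mathbf W).
\end{gather*}
We write $C(\phi)$ for $C(\F_p(\phi))$, and so on. These complexes are perfect, and $C(T)\otimes^L\Omega=C(E[p])$. The Weil pairing and global duality \cite[Theorem 6.3.4]{Ne} give
\begin{equation}\label{dual}
C(T)^\vee\cong C_0(T)^\iota\ \text{ over }\Lambda,\qquad C(\phi)^\vee\cong C_0(\psi)^\iota\ \text{ over }\Omega .
\end{equation}
These isomorphisms come from cup products, so they are compatible with reduction modulo $p$ and with adjoint maps of coefficients.

\begin{lem}\label{local}
Let $w\mid\ell\mid N$. The cohomology of $L_w(T)$ is finitely generated over $\Z_p$, and
\[
\lambda\bigl(H^2(L_w(T))\bigr)=s_\ell\,[a_\ell\equiv\ell\bmod p].
\]
The complex $L_w(\psi)$ is acyclic if $\ell\notin\cL$. If $\ell\in\cL$, its cohomology is finite and
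\[
\chi(L_w(\psi))=s_\ell\bigl([\phi(\ell)=1]-[\psi(\ell)=1]\bigr).
\]
\end{lem}
\begin{proof}
If $\ell\notin\cL$, inertia acts on $\F_p(\psi)$ by a non-trivial character of order prime to $p$, so $L_w(\psi)$ is acyclic. Let $\ell\in\cL$, and let $\sigma\in\Gamma$ be the Frobenius at $w$. The Hochschild--Serre spectral sequence gives $H^0=0$ and
\[
H^1\cong\Omega/(\psi(\ell)\sigma^{-1}-1),\qquad H^2\cong\Omega/(\phi(\ell)^{-1}\sigma^{-1}-1).
\]
The formula for $\chi$ follows from \eqref{factor}. In the same way $L_w(\phi)$ has finite cohomology. Hence so does $L_w(T)\otimes^L\Omega$, which proves the finite generation.

The module $H^2(L_w(T))$ is dual to the sum of $s_\ell$ copies of $E(k)[p^\infty]$, where $k$ is the unramified $\Z_p$-extension of $\Q_\ell$. If $a_\ell=0$, then $V_pE$ has no inertia invariants. Otherwise the inertia invariants form a line on which Frobenius acts by $\ell a_\ell$. Thus $E(k)[p^\infty]$ has corank $[a_\ell\equiv\ell\bmod p]$.
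\end{proof}

In particular $C_0(T)$ and $C(T)$ agree over $\Lambda_{(p)}$. So by \eqref{dual}, an element $x\in H^1(C(T))\otimes\Frac\Lambda$ defines a functional $x^*$ on $H^2(C(T))$. We put
\[
\mathcal P=\prod_{\ell\mid N}(\ell-a_\ell\sigma_\ell)\in\Lambda .
\]

\begin{lem}\label{compare}
The complex $C(T)$ is represented by $[\Lambda^k\to\Lambda^k]$ in degrees $1$ and $2$, and $H^1(C(T))=\fS(E)$ is free. The modules $H^2(C(T))$ and $\fX(E)$ have the same rank, and their torsion submodules have the same $\mu$-invariant. If $\fS(E)$ has rank one, then for $0\neq x\in\fS(E)$ we have
\[
\chi(C(T);x,x^*)=\lambda(\fX(E)_\tors)-2\ind x+2\lambda(\mathcal P).
\]
\end{lem}
\begin{proof}
The kernel of $E[p]\to E[p]^-$ is ramified at each $\mathfrak p\mid p$, so $H^0(C(T)\otimes^L\F_p)=0$. The same holds for $C_0(T)$, and hence $H^3(C(T))=0$ by \eqref{dual}. The Euler characteristic formulas show that $C(T)$ has Euler characteristic zero. This gives the presentation. It follows that $H^1(C(T))$ is reflexive, hence free.

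Put $\mathcal A=E[p^\infty]$. Over $K_\infty$, the local Kummer condition is zero at places prime to $p$, and at places $w\mid p$ it is the kernel of the map to $H^1(K_{\infty,w},\mathcal A^-)$ \cite[\S2]{Gre}. By local duality this gives $H^1(C(T))=\fS(E)$. By global duality, the Pontryagin dual $H$ of $H^2(C(T))$ fits, up to $\iota$, into the exact sequence
\[
0\to\mathcal A(K_\infty)\to\bigoplus_{w\mid N}\mathcal A(K_{\infty,w})\oplus\bigoplus_{w\mid p}\mathcal A^-(K_{\infty,w})\to H\to\mathrm{Sel}_{p^\infty}(E/K_\infty)\to0 .
\]
There are finitely many places of $K_\infty$ above $p$ and their residue fields are finite. So the terms at $p$ are finite. The group $\mathcal A(K_\infty)$ injects into them because $\psi$ is ramified at $p$.

Let $C_f$ be the fibre of $C(T)\to\bigoplus_{w\mid N}H^2(L_w(T))[-2]$. By the above sequence, $H^2(C_f)$ is pseudo-isomorphic to $\fX(E)$ up to $\iota$, and $H^3(C_f)$ is finite. Also $H^1(C_f)=\fS(E)$. Together with Lemma \ref{local}, this proves the assertions on the rank and on $\mu$.

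The local condition of $C_f$ at $w\mid N$ is $H^1(L_w(T))[-1]$. At every height-one prime of $\Lambda$, local duality shows that this condition is its own orthogonal complement. Hence $C_f$ is self-dual at these primes, and the index of $x^*$ relative to $C_f$ equals $\ind x$. Therefore
\[
\chi(C_f;x,x^*)=\lambda(\fX(E)_\tors)-2\ind x .
\]
Since each $\ell\mid N$ splits, Lemma \ref{local} and \eqref{factor} give $\sum_{w\mid N}\lambda(H^2(L_w(T)))=2\lambda(\mathcal P)$. We conclude by Lemma \ref{euler}-(1).
\end{proof}

\subsection{Elliptic units}
Let $A$ be an elliptic curve over a $\Q$-scheme, and let $Z\subset A$ be a subgroup of order $r$. There is a unique function $\theta_{A,Z}$ with divisor $r(0)-Z$ which is invariant under the norm $[a]_*$ for all $a$ prime to $r$. The construction is that of Kato \cite[\S1.10, \S15.4]{Ka}. Locally on the base, choose $g$ with this divisor and write $[a]_*g=c_ag$. Then $c_a^{b^2-1}=c_b^{a^2-1}$, and $\theta_{A,Z}=c_2^{-3}c_3g$ is the only solution. Uniqueness gives the distribution relation
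\begin{equation}\label{dist}
j_*\theta_{A,Z}=\theta_{A',j(Z)}
\end{equation}
for an isogeny $j:A\to A'$ of degree prime to $r$.

For $A=\CC/(\Z+\Z\tau)$ and $Z=\langle1/r\rangle$, the distribution relation of the Siegel functions shows that, up to a constant independent of $z$ and $\tau$,
\begin{equation}\label{theta}
\theta_{A,Z}(z)=\frac{G(z,\tau)^r}{G(rz,r\tau)},\qquad
G(z,\tau)=\prod_{k\geq0}(1-q^ke^{2\pi iz})\prod_{k\geq1}(1-q^ke^{-2\pi iz}).
\end{equation}

Now let $A=\CC/\cO_K$ and $Z=A[\fn_r]$. The elliptic units
\[
z_n=\theta_{A,Z}\bigl(1/(Fp^n)\bigr)\in K(Fp^n)^\times\qquad(n\geq1)
\]
of the ray class fields $K(Fp^n)$ are norm compatible \cite[\S15.5]{Ka}. Let $\tilde\phi$ be the Teichm\"uller lift of $\phi$, and let $\Lambda_2$ be the Iwasawa algebra of the $\Z_p^2$-extension of $K$. Put
\[
C_2=R\Gamma\bigl(G_S,\Z_p(1)\otimes\tilde\phi^{-1}\otimes\Lambda_2\bigr).
\]
The corestrictions of the classes $z_n\otimes1$ define an element $\mathbf z\in H^1(C_2)$.

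\begin{thm}[Rubin \cite{Ru}, Johnson-Leung--Kings {\cite[\S5]{JLK}}]\label{mc}
The module $H^1(C_2)$ has rank one, the modules $H^1(C_2)/\Lambda_2\mathbf z$ and $H^2(C_2)$ are torsion, and
\[
\ch_{\Lambda_2}\bigl(H^1(C_2)/\Lambda_2\mathbf z\bigr)=\ch_{\Lambda_2}H^2(C_2).
\]
\end{thm}

This is the $\Lambda$-main conjecture of \cite{JLK}, which is proved there for all primes $p$ and all characters of finite order. The smoothing factor $r-\tilde\phi(r)\mathrm{Frob}_{\fn_r}$ does not appear, because it is a unit of $\Lambda_2$ by our choice of $r$. Enlarging the modulus from $F_0$ to $F$ multiplies both sides by the same Euler factors.

We have $C_2\otimes^L_{\Lambda_2}\Omega=C(\psi)$. Let $\bar z\in H^1(C(\psi))$ be the image of $\mathbf z$.

\begin{cor}\label{descent}
The $\Omega$-module $H^1(C(\psi))$ is free. If $\bar z\neq0$, then we have the following statements.
\begin{enumerate}
\item[(1)] The cohomology of $C(\psi)\otimes\KK$ is $\KK\bar z$ in degree $1$, and $\chi(C(\psi);\bar z)=0$.
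\item[(2)] The cohomology of $C(\phi)\otimes\KK$ is one-dimensional and lies in degree $2$.
\end{enumerate}
\end{cor}
\begin{proof}
Since $H^0(K,\F_p(\psi))=0$, the complex $C_2$ is represented by $[\Lambda_2^{k+1}\to\Lambda_2^k]$ in degrees $1$ and $2$. This gives the first assertion.

The kernel $H^1(C_2)$ is generated by a vector with coprime entries. The vector of signed maximal minors of the matrix lies in this kernel, and the greatest common divisor of its entries generates $\ch_{\Lambda_2}H^2(C_2)$. So Theorem \ref{mc} says that $\mathbf z$ is a unit times the vector of minors. Hence $\bar z$ is a unit times the vector of minors of the reduced matrix over $\Omega$. If $\bar z\neq0$, then $H^2(C(\psi))$ is torsion and its length is $\ind\bar z$. This proves (1). Statement (2) follows from (1), Lemma \ref{local} and \eqref{dual}.
\end{proof}

\section{The congruence between Heegner points and elliptic units}
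\subsection{Statement of the congruence}
We first choose a curve in the isogeny class of $E$. Let $\pi_0:J_0(N)\to E_0$ be the optimal quotient attached to $f$, and consider
\[
\Pi=\pi_0\circ\prod_{\ell\mid N}(\ell-a_\ell B_{\ell*}):J_0(NF)\to E_0 .
\]
It factors as a surjection $\pi^\flat:J_0(NF)\to E^\flat$ with connected kernel, followed by an isogeny $E^\flat\to E_0$. Put $\omega^\flat=\sum_{(k,N)=1}a_kq^k\,dq/q$. By \eqref{Bd}, we have $\Pi^*\omega_{E_0}=c_{\pi_0}\bigl(\prod_{\ell\mid N}\ell\bigr)\omega^\flat$. Since $p\nmid c_{\pi_0}$ by Mazur \cite[Corollary 4.1]{Ma78}, and pull-backs of N\'eron differentials are $p$-integral, we get
\begin{equation}\label{manin}
(\pi^\flat)^*\omega_{E^\flat}\in\Z_{(p)}^\times\,\omega^\flat .
\end{equation}
Put $\kappa^\flat=\kappa_{\pi^\flat}\in\fS(E^\flat)$. By \eqref{Bd} and \eqref{manin}, we have
\begin{equation}\label{deplete}
\kappa^\flat\in\Z_{(p)}^\times\,\mathcal P\kappa_{E^\flat}.
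\end{equation}

\begin{thm}\label{cong}
We have the following statements.
\begin{enumerate}
\item[(1)] The class $\bar z$ is non-zero.
\item[(2)] There is a non-split exact sequence of $G_\Q$-modules
\[
0\to\F_p(\phi)\to E^\flat[p]\to\F_p(\psi)\to0 .
\]
\item[(3)] Let $\bar\kappa\in H^1(C(\psi))$ be the image of $\kappa^\flat$. There is a unit $u\in\Omega^\times$ such that
\[
\prod_{\ell\in\cL}\bigl(\ell-\phi(\ell)\sigma_\ell\bigr)\cdot\bar z=u\prod_{\ell\in\cL}\bigl(1-\phi(\ell)\sigma_\ell\bigr)\cdot\bar\kappa .
\]
In particular $\bar\kappa\neq0$.
\end{enumerate}
\end{thm}

We will obtain both $\bar z$ and $\bar\kappa$ by evaluating torsors on a modular curve at the points $x_n$, and we will compare the torsors by their $q$-expansions.

\subsection{Preparation for the proof of Theorem \ref{cong}}
Let $\mathcal W$ be the ring of integers of $\Q_p^{\mathrm{ur}}$. We fix an isomorphism $\F_p(\psi)\cong\mu_p$ over $\Q_p^{\mathrm{ur}}$. Let $X$ be the generic fibre of a smooth proper curve over $\mathcal W$ with geometrically connected fibres, and let $Y\subset X$ be the complement of finitely many disjoint sections. A class $t\in H^1_{\text{\'et}}(Y,\mu_p)$ is represented by a rational function $g$ on $X$. Multiply $g$ by a power of $p$ so that it has a non-zero reduction $\bar g$ on the special fibre, and put
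\[
\delta(t)=\dlog\bar g .
\]
The map $\delta$ is additive and commutes with pull-back by finite morphisms over $\mathcal W$. Its values are fixed by the Cartier operator.

\begin{lem}\label{delta}
The class $t$ extends to $X$ if and only if $\delta(t)$ is regular. In this case, $\delta(t)=0$ if and only if $t$ is geometrically trivial.
\end{lem}
\begin{proof}
Write $\mathrm{div}\,g=p\mathfrak d+\sum n_iP_i$, where the $P_i$ are the points of $X\setminus Y$. The divisor of $\bar g$ is the specialization of this divisor. So $\delta(t)$ has at most simple poles, at the points $\bar P_i$, with residues $n_i\bmod p$. This proves the first assertion.

Now suppose $\mathrm{div}\,g=p\mathfrak d$. Then $t$ is geometrically trivial if and only if $\mathfrak d$ is principal. On the other hand, $\delta(t)=0$ if and only if $\bar g$ is a $p$-th power, i.e.\ $\bar{\mathfrak d}$ is principal. These conditions are equivalent, because reduction is injective on the torsion points of the Jacobian over $\mathcal W$ when $p$ is odd.
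\end{proof}

In the rest of this subsection, $M$ is admissible, divisible by $F$ and prime to $D$, and $\xi\in\{\phi,\psi\}$. For $t\in H^1_{\text{\'et}}(Y_0(M)_\Q,\F_p(\xi))$ and $n\geq1$, we put
\[
b_n(t)=\phi(p)^{-n}\bigl(t(x_n)-\phi(p)^{-1}t(x_{n-1})\bigr)\in H^1(K[p^n],\F_p(\xi)).
\]

\begin{dfn}
We call $t$ \textit{coherent} if the classes $b_n(t)$ are compatible under corestriction. In this case, their corestrictions to the fields $K_m$ define an element
\[
h(t)\in\varprojlim_mH^1(K_m,\F_p(\xi)).
\]
\end{dfn}

By \eqref{Bd}, if $t$ is coherent then so is $B_d^*t$, and $h(B_d^*t)=\sigma_dh(t)$. We write $t^{\mathrm{geo}}$ for the restriction of $t$ to the curve over $\overline\Q$.

\begin{prp}\label{nonvan}
Let $t\in H^1_{\text{\'et}}(X_0(M)_\Q,\F_p(\xi))$ be coherent. Assume one of the following conditions:
\begin{enumerate}
\item[(a)] $\xi=\psi$ and $\delta(t)\neq0$.
\item[(b)] $t^{\mathrm{geo}}\neq0$, and $U_\ell\,t^{\mathrm{geo}}=0$ for some prime $\ell\mid M$.
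\end{enumerate}
Then $h(t)$ is not $\Omega$-torsion.
\end{prp}
\begin{proof}
Put $t'=\sum_{d\mid D}B_d^*t=\prod_{\ell'\mid D}(1+B_{\ell'}^*)\,t$. This is a class on $X_0(MD)$.

\textit{Step 1. The pull-back of $t'$ to $X(MD)_{\overline\Q}$ is non-zero.}
In case (a), the $q$-expansions of $\delta(t')$ and $\delta(t)$ have the same leading term, so $\delta(t')\neq0$. Since $p\nmid MD$, the pull-back of $\delta(t')$ to $X(MD)_{\overline\F_p}$ is non-zero, and we apply Lemma \ref{delta}.

In case (b), Theorem \ref{ihara}-(2) shows that each operator $1+B_{\ell'}^*$ is injective on $p$-torsion, since $p$ is odd. So $(t')^{\mathrm{geo}}$ is non-zero, and it is killed by $U_\ell$. Regard it as a homomorphism $\Gamma_0(MD)\to\F_p$ which vanishes on parabolic elements. If it vanished on $\Gamma(MD)$, it would vanish on $\Gamma_1(MD)$ and factor through $(\Z/MD\Z)^\times$. But $U_\ell$ acts on such homomorphisms as multiplication by $\ell$. This is a contradiction.

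\textit{Step 2. Reduction at inert primes.}
Let $\nu\equiv-1\pmod{pMD}$ be a prime so large that $t'$ extends to $X_0(MD)$ over $\Z_\nu$. Then $\nu$ is inert in $K$ and splits completely in $K[p^\infty]/K$, and $\xi$ is trivial on $G_{\F_{\nu^2}}$. Evaluation of $t'$ defines a function
\[
e_\nu:X_0(MD)^{\mathrm{ss}}(\F_{\nu^2})\to H^1(\F_{\nu^2},\F_p)=\F_p .
\]
We claim that $e_\nu$ is not constant. Otherwise we may subtract a constant class from $t'$ over $\F_{\nu^2}$ to make $e_\nu$ zero. The pull-back to $X(MD)$ is then a torsor in which all supersingular points split completely. It is geometrically non-trivial by Step 1 and smooth proper base change. This contradicts Theorem \ref{ihara}-(1).

\textit{Step 3. Galois orbits.}
Let $\mathcal R$ be a set of representatives of $\Delta/(\Delta\cap\cG^{\mathrm{rat}})$. By \eqref{genus} and \eqref{Bd}, we have
\[
y_n:=\sum_{\sigma\in\Delta}\sigma t(x_n)=\sum_{\sigma\in\mathcal R}t'(\sigma x_n).
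\]
For $g\in\cG$, the localization of $gy_n$ at a chosen place above $\nu$ is the unramified class $\sum_{\sigma\in\mathcal R}e_\nu(\mathrm{red}_\nu(\sigma gx_n))$. Let $Q$ be any finite set of primes as in Step 2. By Theorem \ref{cornut}, the $\cG$-orbit of $y_n$ has at least $2^{\sharp Q}$ elements for large $n$. Thus the size of this orbit is unbounded.

Suppose now that $h(t)$ is torsion. Let $\gamma$ be a topological generator of $\Gamma$. Choose $n_0\geq1$ such that $\Delta$ injects into $\Gal(K[p^{n_0}]/K)$. Choose $k$ such that $\gamma^{p^k}-1$ kills both $h(t)$ and $y_{n_0}$. For $n>n_0$, the component of $h(t)$ over $K[p^n]^\Delta$ restricts to
\[
\phi(p)^{-n}\bigl(y_n-\phi(p)^{-1}y_{n-1}\bigr)
\]
over $K[p^n]$. By induction on $n$, the element $\gamma^{p^k}-1$ kills $y_n$ for all $n\geq n_0$. So the orbit of $y_n$ has at most $p^k$ elements, which is a contradiction.
\end{proof}

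Next we construct the torsor which gives elliptic units. A point of $Y_0(F^2r)$ is a cyclic isogeny $A_1\to A_{F^2r}$, with intermediate curves $A_d$ for $d\mid F^2r$. On $A=A_F$ we have the subgroups
\[
Z^+=\ker(A_F\to A_{F^2}),\qquad Z^-=\ker(A_F\to A_1),\qquad Z=\ker(A_F\to A_{Fr}),
\]
where the second map is the dual isogeny. We have $A[F]=Z^+\oplus Z^-$. For a primitive $F$-th root of unity $\eta$, put
\[
u_\eta=\prod\theta_{A,Z}(P^++P^-),
\]
where the product runs over the pairs $(P^+,P^-)\in Z^+\times Z^-$ whose Weil pairing is $\eta$. This is a unit on $Y_0(F^2r)$ over $\Q(\mu_F)$, and $\sigma(u_\eta)=u_{\sigma\eta}$ for $\sigma\in G_\Q$. Put $\zeta=e^{2\pi i/F}$. Since $\mu_p\otimes\phi^{-1}=\F_p(\psi)$, Kummer theory gives a class
\[
t_\Eis=\Cor_{\Q(\mu_F)/\Q}(u_\zeta\otimes1)\in H^1_{\text{\'et}}(Y_0(F^2r)_\Q,\F_p(\psi)).
\]
For $c\in(\Z/F\Z)^\times$ we have
\begin{equation}\label{twist}
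\Cor_{\Q(\mu_F)/\Q}(u_{\zeta^c}\otimes1)=\phi(c)\,t_\Eis .
\end{equation}

\begin{lem}\label{cm}
The class $t_\Eis$ is coherent, and $h(t_\Eis)\in\F_p^\times\bar z$.
\end{lem}
\begin{proof}
In $A=\CC/\cO_K$, write $1/(Fp^n)=y_p+y_F$. Here $y_p$ generates $\langle1/p^n\rangle$, and $y_F=p^{-n}\cdot(1/F)$ with the inverse taken modulo $F$. Let $H$ be the group of elements of norm one in $(\cO_K/F\cO_K)^\times$. The Galois group of $K(Fp^n)$ over $K[p^n](\mu_F)$ is $\bigl((\Z/p^n\Z)^\times\times H\bigr)/\{\pm1\}$. Hence the norm $z_n'$ of $z_n$ to $K[p^n](\mu_F)$ satisfies
\[
(z_n')^2=\prod_{\beta\in H}\ \prod_{c\in(\Z/p^n\Z)^\times}\theta_{A,Z}(cy_p+\beta y_F).
\]

Let $j_k:A\to\CC/\cO_k=A_{k,F}$ be the isogeny induced by multiplication by $p^k$. Its kernel is $\langle1/p^k\rangle$. By \eqref{dist}, the inner product above is $\theta(j_n\beta y_F)/\theta(j_{n-1}\beta y_F)$, where the two functions $\theta$ are those of $A_{n,F}$ and $A_{n-1,F}$.

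At the point $x_k$, the subgroups $Z^+$, $Z^-$ and $Z$ are the kernels of $\fn_F$, $\bar\fn_F$ and $\fn_r$. Let $\eta=\zeta^{c_0}$ be the Weil pairing of the $\fn_F$- and $\bar\fn_F$-components of $1/F\in A$. As $\beta$ runs over $H$, the point $j_k\beta y_F$ runs over all $P^++P^-$ with Weil pairing $\eta^{p^{k-2n}}$. Therefore
\[
(z_n')^2=u_{\eta^{p^{-n}}}(x_n)\big/u_{\eta^{p^{-n-1}}}(x_{n-1}).
\]
The field $K[p^n]$ is unramified over $\Q$ at the primes dividing $F$, so it is linearly disjoint from $\Q(\mu_F)$. By \eqref{twist}, we obtain
\[
2\Cor_{K(Fp^n)/K[p^n]}(z_n\otimes1)=\phi(c_0)\,b_n(t_\Eis).
\]
The lemma follows from the norm compatibility of the $z_n$.
\end{proof}

We introduce the operators
\[
\mathcal D_1=\prod_{\ell\in\cL}\bigl(\ell-\phi(\ell)B_\ell^*\bigr),\qquad
\mathcal D_2=\bigl(r-\phi(r)B_r^*\bigr)\prod_{\ell\in\cL}\bigl(1-\phi(\ell)B_\ell^*\bigr).
\]

\begin{lem}\label{qexp}
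On $X_0(NF^3r)_{\overline\F_p}$, the differential $\delta(\mathcal D_1t_\Eis)$ is a non-zero multiple of $\mathcal D_2\omega^\flat$, and $\mathcal D_2\omega^\flat\neq0$.
\end{lem}
\begin{proof}
At the point $\tau$ we have $A=\CC/(\Z+\Z F\tau)$, $Z^+=\langle1/F\rangle$, $Z^-=\langle\tau\rangle$ and $Z=\langle1/r\rangle$. We normalize the Weil pairing so that it takes the value $\zeta^{ab}$ on $(b/F,a\tau)$. Over $\Q(\mu_F)$, the class $t_\Eis$ becomes $\sum_c\phi(c)^{-1}u_{\zeta^c}$. So \eqref{theta} gives
\[
\delta(t_\Eis)=\bigl(r-\phi(r)B_r^*\bigr)\Phi,\qquad
\Phi=\sum_{a,b}\phi(ab)^{-1}\dlog G(a\tau+b/F,F\tau),
\]
where $a$ and $b$ run over the integers between $0$ and $F$ which are prime to $F$. Expanding the product $G$, we get
\[
\Phi=-2\sum_{(d,N)=1}\ \sum_{m\geq1}\psi(d)\Bigl(\sum_b\phi(b)^{-1}\zeta^{bm}\Bigr)q^{dm}\,\frac{dq}q .
\]
The sum over $b$ is the product of a primitive Gauss sum modulo $F_0$ and a Ramanujan sum modulo $F/F_0$. It equals $g\,\phi(m)\prod_{\ell\in\cL}(1-\ell\,[\ell\mid m])$, where $g\in\overline\F_p$ does not depend on $m$, and $g\neq0$ because $p\nmid F_0$. By \eqref{Bd}, this means
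\[
\Phi=-2g\prod_{\ell\in\cL}\bigl(1-\phi(\ell)B_\ell^*\bigr)\mathcal E,\qquad
\mathcal E=\sum_{(d,N)=1}\ \sum_{m\geq1}\psi(d)\phi(m)q^{dm}\,\frac{dq}q .
\]
Thus $\delta(t_\Eis)=-2g\,\mathcal D_2\mathcal E$.

Up to the factor $F/F_0$, the operator $\mathcal D_1$ removes from $\mathcal E$ the terms with $(m,N)>1$. For $k$ prime to $N$ we have $a_k\equiv\sum_{dm=k}\psi(d)\phi(m)\pmod p$. Hence $\mathcal D_1\mathcal E=(F/F_0)\,\omega^\flat$, and the first assertion follows from the $q$-expansion principle. The coefficient of $q$ in $\mathcal D_2\omega^\flat$ is $r$, which proves the second.
\end{proof}

\subsection{Proof of Theorem \ref{cong}}
We prove the first assertion. By Lemmas \ref{delta} and \ref{qexp}, the class $\mathcal D_1t_\Eis$ extends to $X_0(NF^3r)$ and satisfies condition (a) of Proposition \ref{nonvan}. So $h(\mathcal D_1t_\Eis)$ is non-zero. It is a multiple of $\bar z$ by Lemma \ref{cm}, and hence $\bar z\neq0$.

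We prove the second assertion. Let $\rho:E^\flat[p]\to\F_p(\xi)$ be a $G_\Q$-equivariant surjection. Push out the $E^\flat[p]$-torsor $[p]:E^\flat\to E^\flat$ along $\rho$, and pull it back by $x\mapsto\pi^\flat(x-\infty)$. This gives a class $t_\rho$ on $X_0(NF)$ whose value at $x$ is the image under $\rho$ of the Kummer class of $\pi^\flat(x-\infty)$. Since $\alpha\equiv\phi(p)$, the class $t_\rho$ is coherent, and $h(t_\rho)$ is the image of $\kappa^\flat$ under $\rho$.

We have $t_\rho^{\mathrm{geo}}\neq0$, because $\pi^\flat$ has connected kernel. For $\ell\mid N$ we have $U_\ell\omega^\flat=0$ in characteristic zero, so $\pi^\flat U_\ell=0$ and $U_\ell t_\rho^{\mathrm{geo}}=0$. By Proposition \ref{nonvan}, the class $h(t_\rho)$ is not torsion.

Suppose $\xi=\phi$. Locally at $p$, the map $\rho$ then factors through $E^\flat[p]^-$. So it induces a map $C(T_pE^\flat)\to C(\phi)$, and $h(t_\rho)$ comes from $H^1(C(\phi))$. This module is torsion by the first assertion and Corollary \ref{descent}-(2), which is a contradiction. Thus $E^\flat[p]$ has no quotient $\F_p(\phi)$, and the second assertion follows.

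We prove the third assertion. Take $\rho$ with $\xi=\psi$, so that $h(t_\rho)=\bar\kappa$. By Lemma \ref{delta}, the torsor on $E^\flat$ defined by $\rho$ gives a non-zero regular differential on $E^\flat_{\overline\F_p}$. By \eqref{manin}, the map $X_0(NF)\to E^\flat$ is finite over $\mathcal W$, and $\delta(t_\rho)$ is a non-zero multiple of $\omega^\flat$. Now Lemma \ref{qexp} gives
\[
\delta(\mathcal D_1t_\Eis)=c\,\delta(\mathcal D_2t_\rho)\neq0
\]
for some $c\in\overline\F_p^\times$. Both values of $\delta$ are fixed by the Cartier operator, so $c\in\F_p^\times$.

By Lemma \ref{delta}, the coherent class $t=\mathcal D_1t_\Eis-c\,\mathcal D_2t_\rho$ is geometrically trivial. Hence it comes from $H^1(\Q,\F_p(\psi))$. For fixed $m$ and large $n$, the degree $[K[p^n]:K_m]$ is divisible by $p$, so $h(t)=0$. By Lemma \ref{cm}, this means
\[
\prod_{\ell\in\cL}\bigl(\ell-\phi(\ell)\sigma_\ell\bigr)\bar z\in\F_p^\times\bigl(r-\phi(r)\sigma_r\bigr)\prod_{\ell\in\cL}\bigl(1-\phi(\ell)\sigma_\ell\bigr)\bar\kappa .
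\]
The factor $r-\phi(r)\sigma_r$ is a unit since $\psi(r)\neq1$. The left side is non-zero by \eqref{factor} and the freeness of $H^1(C(\psi))$. This finishes the proof of Theorem \ref{cong}. \qed

\section{A calculation of the Iwasawa invariants}
\subsection{The $\lambda$-invariant}
Put $T^\flat=T_pE^\flat$.

\begin{prp}\label{lambda}
The modules $H^1(C(T^\flat))_{(p)}$ and $H^2(C(T^\flat))_{(p)}$ are free of rank one over $\Lambda_{(p)}$, and $\kappa_{E^\flat}$ is a basis of the first. For every curve $E$ in the isogeny class, $\fS(E)$ and $\fX(E)$ have rank one and
\[
\lambda(\fX(E)_\tors)=2\lambda(\fS(E)/\Lambda\kappa_\pi).
\]
\end{prp}
\begin{proof}
In Theorem \ref{cong}-(2), the submodule $\F_p(\phi)$ maps isomorphically onto $E^\flat[p]^-$. So we have an exact triangle
\begin{equation}\label{tri}
C(\phi)\to C(T^\flat)\otimes^L\Omega\to C(\psi).
\end{equation}
By Corollary \ref{descent} and Theorem \ref{cong}, the class $\bar\kappa$ is a basis of $H^1(C(\psi))\otimes\KK$. It lifts to the middle term, so the connecting map vanishes over $\KK$. Hence $C(T^\flat)\otimes^L\KK$ has one-dimensional cohomology in each of the degrees $1$ and $2$.

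It follows that $C(T^\flat)_{(p)}$ is represented by $[\Lambda_{(p)}\to\Lambda_{(p)}]$. The cocycle $\kappa^\flat$ has non-zero reduction, so it generates the first term, and the differential is zero. By \eqref{factor} and \eqref{deplete}, the class $\kappa_{E^\flat}$ is also a basis. This proves the first assertion, and Lemma \ref{compare} gives the ranks.

We now compute the Euler characteristic. Put
\[
\varepsilon=\sum_{\ell\in\cL}s_\ell\bigl([\phi(\ell)=1]-[\psi(\ell)=1]\bigr).
\]
Theorem \ref{cong}-(3) and \eqref{factor} give $\ind\bar\kappa=\ind\bar z-\varepsilon$. By Corollary \ref{descent}-(1), we get
\[
\chi(C(\psi);\bar\kappa)=\varepsilon .
\]
There are two primes of $K$ above each $\ell\mid N$, so $\sum_{w\mid N}\chi(L_w(\psi))=2\varepsilon$ by Lemma \ref{local}. Let $\bar\kappa^*$ be the functional on $H^2(C(\phi))$ attached to $\bar\kappa$ by \eqref{dual}. Lemma \ref{euler}-(1) and (2) give
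\[
\chi(C(\phi);\bar\kappa^*)=\chi(C_0(\psi);\bar\kappa)=\varepsilon-2\varepsilon=-\varepsilon .
\]

The maps $\F_p(\phi)\to E^\flat[p]$ and $E^\flat[p]\to\F_p(\psi)$ are adjoint under the Weil pairing. So the reduction of $(\kappa^\flat)^*$ restricts to $\bar\kappa^*$ on $H^2(C(\phi))$. By \eqref{dual}, the functional $(\kappa^\flat)^*$ is a basis over $\Lambda_{(p)}$. Applying Lemma \ref{euler}-(3), and then Lemma \ref{euler}-(1) to \eqref{tri}, we obtain
\[
\chi\bigl(C(T^\flat);\kappa^\flat,(\kappa^\flat)^*\bigr)=\varepsilon-\varepsilon=0 .
\]
By \eqref{deplete} we have $\ind\kappa^\flat=\lambda(\mathcal P)+\ind\kappa_{E^\flat}$. Thus Lemma \ref{compare} gives
\[
\lambda(\fX(E^\flat)_\tors)=2\ind\kappa_{E^\flat}.
\]
This is the required equality for $E^\flat$, since $\fS(E^\flat)$ is free. The ranks and both sides of the equality are invariant under isogeny.
\end{proof}

\subsection{Variation in the isogeny class}
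The following argument is of the type used by Perrin-Riou in \cite{PR89}.

\begin{prp}\label{mu}
For every curve $E$ in the isogeny class, we have $\mu(\fX(E)_\tors)=0$ and $\mu(\fS(E)/\Lambda\kappa_\pi)=\ord_pc_\pi$.
\end{prp}
\begin{proof}
Choose a cyclic isogeny $j:E^\flat\to E$ over $\Q$, and let $k=\ord_p(\deg j)$. By Theorem \ref{cong}-(2), the only stable line in $E^\flat[p]$ is $\F_p(\phi)$. So all composition factors of the $p$-part of $\ker j$ are $\F_p(\phi)$, and $\ker j$ meets the formal group at $p$ trivially. Hence $j$ is \'etale at $p$. In particular $j^*\omega_E\in\Z_{(p)}^\times\omega_{E^\flat}$, and $T/jT^\flat$ maps isomorphically onto $T^-/j(T^\flat)^-$.

The cone of $j:C(T^\flat)\to C(T)$ is therefore a successive extension of $k$ copies of $C(\phi)$. By Corollary \ref{descent}-(2), its cohomology over $\Lambda_{(p)}$ lies in degree $2$ and has length $k$. So $j$ induces an isomorphism $\fS(E^\flat)_{(p)}\cong\fS(E)_{(p)}$. It sends $\kappa_{E^\flat}$ to a unit multiple of $\kappa_E$. By Proposition \ref{lambda}, the class $\kappa_E=c_\pi^{-1}\kappa_\pi$ is a basis of $\fS(E)_{(p)}$, which proves the second equality.

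We also get an injection
\[
j_2:H^2(C(T^\flat))_{(p)}\to H^2(C(T))_{(p)}
\]
whose source is free and whose cokernel has length $k$. By \eqref{dual}, its $\Lambda_{(p)}$-linear transpose is, up to $\iota$, the map $\fS(E)_{(p)}\to\fS(E^\flat)_{(p)}$ induced by the dual isogeny $\hat\jmath$. This map has cokernel of length $k$, since $\hat\jmath j=\deg j$. So the image of $j_2$ already has colength $k$ in the torsion-free quotient of $H^2(C(T))_{(p)}$. Therefore $H^2(C(T))_{(p)}$ is torsion-free, and Lemma \ref{compare} gives the first equality.
\end{proof}

\subsection{Proof of Theorem A}\label{secA}
The representation $V_pE$ is irreducible. By Ribet's lemma \cite[Proposition 2.1]{Ri76}, the isogeny class contains a curve $E'$ such that $\F_p(\psi)$ is the only $G_\Q$-stable line of $E'[p]$. The subspace $E'(K)[p]$ is $G_\Q$-stable and does not contain this line, so it is zero. Thus Theorem \ref{koly} applies to $E'$.

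A divisibility in $\Lambda[1/p]$ is unaffected by isogenies, so the conclusion of Theorem \ref{koly} holds for $E$. By Proposition \ref{lambda}, it is an equality in $\Lambda[1/p]$. By Proposition \ref{mu}, both sides of the formula in Conjecture \ref{conj} have $\mu$-invariant zero. Hence they are equal. \qed

\medskip
We close with an example. Let $E=X_0(11)$, $p=5$ and $K=\Q(\sqrt{-7})$. Then $11$ splits in $K$, $5$ is inert, and $E[5]\cong\Z/5\Z\oplus\mu_5$. Theorem A, applied to the identity parametrization, gives
\[
\ch_\Lambda(\fX(E)_\tors)=\ch_\Lambda(\fS(E)/\Lambda\kappa_{\mathrm{id}})^2,
\]
and this ideal is prime to $5$. Here $\phi=\mathbf 1$ and $\cL=\{11\}$. The curve $E^\flat$ is $X_1(11)$, the only curve in the class which does not contain $\mu_5$. Since $11\equiv1\pmod5$, the Euler factors in Theorem \ref{cong}-(3) cancel, and $\bar\kappa$ is a unit multiple of $\bar z$.

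\begin{thebibliography}{99}

\bibitem{BCK}
A. Burungale, F. Castella, C.-H. Kim,
\textit{A proof of Perrin-Riou's Heegner point main conjecture},
Algebra Number Theory 15 (2021), 1627--1653.

\bibitem{CGLS}
F. Castella, G. Grossi, J. Lee, C. Skinner,
\textit{On the anticyclotomic Iwasawa theory of rational elliptic curves at Eisenstein primes},
Invent. Math. 227 (2022), 517--580.

\bibitem{CGS}
F. Castella, G. Grossi, C. Skinner,
\textit{Mazur's main conjecture at Eisenstein primes},
Math. Ann. (2025); arXiv:2303.04373.

\bibitem{Co}
C. Cornut,
\textit{Mazur's conjecture on higher Heegner points},
Invent. Math. 148 (2002), 495--523.

\bibitem{Gre}
R. Greenberg,
\textit{Iwasawa theory for elliptic curves},
Arithmetic theory of elliptic curves (Cetraro, 1997), 51--144, Lecture Notes in Math. 1716, Springer, 1999.

\bibitem{GV}
R. Greenberg, V. Vatsal,
\textit{On the Iwasawa invariants of elliptic curves},
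Invent. Math. 142 (2000), 17--63.

\bibitem{Gro}
B. Gross,
\textit{Heegner points on $X_0(N)$},
Modular forms (Durham, 1983), 87--105, Horwood, 1984.

\bibitem{Ho}
B. Howard,
\textit{The Heegner point Kolyvagin system},
Compos. Math. 140 (2004), 1439--1472.

\bibitem{Ih}
Y. Ihara,
\textit{On modular curves over finite fields},
Discrete subgroups of Lie groups and applications to moduli (Bombay, 1973), 161--202, Oxford Univ. Press, 1975.

\bibitem{JLK}
J. Johnson-Leung, G. Kings,
\textit{On the equivariant main conjecture for imaginary quadratic fields},
J. Reine Angew. Math. 653 (2011), 75--114; arXiv:0804.2828.

\bibitem{Ka}
K. Kato,
\textit{$p$-adic Hodge theory and values of zeta functions of modular forms},
Ast\'erisque 295 (2004), 117--290.

\bibitem{KY}
T. Keller, M. Yin,
\textit{On the anticyclotomic Iwasawa theory of newforms at Eisenstein primes of semistable reduction},
arXiv:2402.12781.

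\bibitem{KM}
F. Knudsen, D. Mumford,
\textit{The projectivity of the moduli space of stable curves I},
Math. Scand. 39 (1976), 19--55.

\bibitem{Kr}
D. Kriz,
\textit{Generalized Heegner cycles at Eisenstein primes and the Katz $p$-adic $L$-function},
Algebra Number Theory 10 (2016), 309--374.

\bibitem{LR}
D. Loeffler, \'O. Rivero,
\textit{Eisenstein degeneration of Euler systems},
J. Reine Angew. Math. 814 (2024).

\bibitem{Ma78}
B. Mazur,
\textit{Rational isogenies of prime degree},
Invent. Math. 44 (1978), 129--162.

\bibitem{Ma79}
B. Mazur,
\textit{On the arithmetic of special values of $L$ functions},
Invent. Math. 55 (1979), 207--240.

\bibitem{Ne}
J. Nekov\'a\v r,
\textit{Selmer complexes},
Ast\'erisque 310 (2006).

\bibitem{PR87}
B. Perrin-Riou,
\textit{Fonctions $L$ $p$-adiques, th\'eorie d'Iwasawa et points de Heegner},
Bull. Soc. Math. France 115 (1987), 399--456.

\bibitem{PR89}
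B. Perrin-Riou,
\textit{Variation de la fonction $L$ $p$-adique par isog\'enie},
Adv. Stud. Pure Math. 17 (1989), 347--358.

\bibitem{PoR}
J. Polo, \'O. Rivero,
\textit{Irregular weight-one Eisenstein series and Euler systems},
arXiv:2611.17210.

\bibitem{Ri76}
K. Ribet,
\textit{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$},
Invent. Math. 34 (1976), 151--162.

\bibitem{Ri84}
K. Ribet,
\textit{Congruence relations between modular forms},
Proc. International Congress of Mathematicians (Warsaw, 1983), 503--514, PWN, 1984.

\bibitem{Ru}
K. Rubin,
\textit{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields},
Invent. Math. 103 (1991), 25--68.

\bibitem{Va}
V. Vatsal,
\textit{Multiplicative subgroups of $J_0(N)$ and applications to elliptic curves},
J. Inst. Math. Jussieu 4 (2005), 281--316.

\end{thebibliography}
\end{document}
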